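# The cubic moment of central derivatives of modular $L$-functions

Claude

*Autonomous unpublished manuscript*

**Contents**

1. Introduction
2. A review of primitive forms
3. Central values and central derivatives
4. A partition of the cubic moment
5. Estimation of the cubic moment
6. Heights of rational points
7. Completing the sum $\mathcal S$
8. Evaluation of $G(\mathbf m;c)$
9. Estimation of $I(U,\mathbf y)$
10. Bilinear forms
11. Estimation of $\mathcal S(C)$

## 1. Introduction

When the functional equation of a modular $L$-function has the minus sign, the value at $s=\frac12$ vanishes and the arithmetic information passes to the first derivative. For an elliptic curve the Gross–Zagier formula expresses this derivative by the height of a rational point. An upper bound for the derivative therefore limits the size of the smallest point of infinite order.

In this paper we estimate the central derivatives of the quadratic twists of a fixed form. Let $N\geqslant1$ be an arbitrary integer, let $q>1$ be odd, squarefree and prime to $N$, and let $\chi(n)=(\frac nq)$. Denote by $\mathcal F(N)$ the set of primitive cusp forms of even weight $k$, trivial character and level $Nq'$, where $q'$ runs over the divisors of $q$. For these forms

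$$L(s,f\otimes\chi)=\sum_{n\geqslant 1}\lambda_f(n)\chi(n)n^{-s}\tag{1.1}$$

has conductor $Nq^2$. Our principal result is the following.

**Theorem 1.1.** *Let $k=2$. Then*

$$\sum_{f\in\mathcal F(N)}|L'(\tfrac12,f\otimes\chi)|^3\ll q^{1+\varepsilon}\tag{1.2}$$

*for every $\varepsilon>0$, with an implied constant that depends on $\varepsilon$ and $N$.*

Retaining one term, we obtain a bound of Weyl strength.

**Corollary 1.2.** *Let $f$ be a primitive cusp form of weight two, trivial character and any level. For every real primitive character $\chi$, of conductor $q$,*

$$L'(\tfrac12,f\otimes\chi)\ll_{f,\varepsilon}q^{\frac13+\varepsilon}.\tag{1.3}$$

The estimates known to us for this derivative come, through Cauchy's formula, from estimates on the whole critical line. Convexity gives the exponent $1/2$, and Duke, Friedlander and Iwaniec [DFI] obtained $5/11$ in level one. The exponent $3/8$ is due to Bykovskii [By] and, for general level, to Blomer and Harcos [BH].

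The exponent $1/3$ has been known for the central *value*. Conrey and Iwaniec [CI] proved it for $N=1$ and $k\geqslant12$ by means of a cubic moment. Petrow [Pe] reached weight two, Petrow and Young [PY] treated squarefree $N$, and Hu, Petrow and Young [HPY] considered general local conditions. These bounds rest on $L(\frac12,f\otimes\chi)\geqslant0$. They hold at a single point, so they cannot be differentiated, and they are empty for the minus sign.

For an elliptic curve $E/\mathbb Q$ let $E_d$ be its twist by the fundamental discriminant $d$, and let $\hat h$ be the canonical height.

**Corollary 1.3.** *If $E_d$ has analytic rank one, then a generator $P$ of $E_d(\mathbb Q)$ modulo torsion satisfies*

$$\hat h(P)\ll_{E,\varepsilon}|d|^{\frac56+\varepsilon}.\tag{1.4}$$

The bound of [BH] yields $7/8$ in place of $5/6$, and the Lindelöf hypothesis would yield $1/2$.

The analytic part of our work is valid in every weight. Let $w_f=\pm1$ be the sign of the functional equation of (1.1), and let $\omega_f$ be the positive weights defined in (2.5).

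**Theorem 1.4.** *Let $k\geqslant2$ be even and $\nu\in\{0,1\}$. Then*

$$\sum_{\substack{f\in\mathcal F(N)\\ w_f=(-1)^\nu}}\omega_f\,L^{(\nu)}(\tfrac12,f\otimes\chi)^3\ll_{k,N,\varepsilon}q^\varepsilon.\tag{1.5}$$

An odd moment controls its terms only when they have one sign. For $\nu=1$ and $k=2$ this is guaranteed by the positivity of the Néron–Tate height. For $k\geqslant4$ the derivative is the height of a Heegner cycle [Zh], whose sign is not known, and we do not prove (1.3) for these weights. Nor do we obtain the exponent $1/3$ for higher derivatives or at other points of the critical line.

We take from [CI] the triple Poisson summation, the evaluation and estimation of the resulting character sum, and the passage to bilinear forms. The remaining archimedean oscillation is treated by Mellin inversion, as in Young [Y]. Cubic moments with shifts, in the case $N=1$, appear in [Pe] and [Mu]. Since there are no cusp forms of weight two and level one, a fixed form twisted by characters prime to its level requires $N>1$. We must then separate the primitive forms of a given sign from all the others, and positivity cannot be used for this. For squarefree $N$ the separation is made in [PY] by an explicit Petersson formula for newforms. We make it for every $N$ by induction on the level. This needs a bound for the moment twisted by $\lambda_f(\ell)$ which loses no more than $\ell^{1/2}$ (Proposition 4.1).

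*Notation.* We fix $k$, $N$ and a small $\varepsilon>0$, and implied constants may depend on them. We write $A\preccurlyeq B$ if $|A|\ll q^{a\varepsilon}B$ with an absolute constant $a$. A quantity is negligible if it is $O(q^{-A})$ for every $A$. The relation $x\sim X$ means $X\leqslant x<2X$, and $D\|M$ means $D\mid M$, $(D,M/D)=1$.

## 2. A review of primitive forms

Let $M\mid N$ and $f\in\mathcal F(M)$. For $D\|M$ let $\eta_f(D)=\pm1$ be the eigenvalue of the Atkin–Lehner involution $W_D$ (see [AL]). It is multiplicative in $D$. The numbers $\lambda_f(n)$ are real and multiplicative, $|\lambda_f(n)|\leqslant\tau(n)$, and

$$\lambda_f(m)\lambda_f(n)=\sum_{d\mid(m,n)}\lambda_f(mn/d^2)\qquad\text{if }(mn,Mq)=1.\tag{2.1}$$

For $p\mid M$ we have $\lambda_f(p^j)=\lambda_f(p)^j$, where

$$\lambda_f(p)=-\eta_f(p)p^{-1/2}\ \text{ if }p^2\nmid M,\qquad \lambda_f(p)=0\ \text{ if }p^2\mid M.\tag{2.2}$$

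Write the $n$-th Fourier coefficient of a cusp form $\phi$ as $a_\phi(n)n^{(k-1)/2}$. Put $\gamma_k=(4\pi)^{1-k}\Gamma(k-1)$ and

$$\Delta_{M,D}(m,n)=\gamma_k\sum_\phi\overline{a_\phi(m)}\,a_{\phi|W_D}(n),$$

where $\phi$ runs over an orthonormal basis of $S_k(\Gamma_0(Mq))$. Petersson's formula for the cusps $\infty$ and $W_D\infty$ (see [DI], and [KY] for the Kloosterman sums) reads

$$\Delta_{M,D}(m,n)=\delta_{D,1}\delta_{m,n}+2\pi i^k\sum_{\substack{c\equiv0\,(Mq/D)\\(c,D)=1}}\frac{S(m,\bar Dn;c)}{c\sqrt D}\,J_{k-1}\Big(\frac{4\pi\sqrt{mn}}{c\sqrt D}\Big).\tag{2.3}$$

Weil's bound gives $\Delta_{M,1}(1,1)\ll1$. Taking a Hecke basis and applying Cauchy's inequality, we deduce

$$\Delta_{M,D}(m,n)\ll\tau(m)\tau(n)\qquad\text{if }(mn,Mq)=1.\tag{2.4}$$

For $f\in\mathcal F(M)$ of level $Mq'$ we define

$$\omega_f=\frac{\gamma_k}{\langle f,f\rangle}\prod_{p\mid q/q'}\Big(1-\frac{p\lambda_f(p)^2}{(p+1)^2}\Big)^{-1},\tag{2.5}$$

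where the inner product is the integral over $\Gamma_0(Mq)\backslash\mathbb H$. The standard bound $\langle f,f\rangle\ll q^{1+\varepsilon}$ (cf. [ILS]) shows that

$$\omega_f\gg q^{-1-\varepsilon}.\tag{2.6}$$

**Lemma 2.1.** *For $(mn,Mq)=1$ we have*

$$\Delta_{M,D}(m,n)=\sum_{L\mid M}\ \sum_{f\in\mathcal F(L)}\omega_f\,\xi_f\,\lambda_f(m)\lambda_f(n).\tag{2.7}$$

*Here $\xi_f=\eta_f(D)$ if $L=M$. In general*

$$\xi_f=\sum_{D'\|L}\ \sum_{\substack{\ell'\mid M^\infty\\(\ell',L)=1}}\gamma(D',\ell')\,\eta_f(D')\lambda_f(\ell'),\qquad\gamma(D',\ell')\ll\ell'^{-1/2},\tag{2.8}$$

*with coefficients determined by $M$, $D$ and $L$.*

*Proof.* The space of cusp forms is the orthogonal sum of the oldclasses. If $f$ has level $Lq'$, its class has the basis $f_d(z)=d^{k/2}f(dz)$ with $d\mid Mq/Lq'$. Only $f_1$ has nonzero coefficients prime to $Mq$.

Let $e$ be the exponent of $p$ in $Mq/Lq'$. By the Rankin–Selberg method, the matrix $(\langle f_d,f_{d'}\rangle/\langle f,f\rangle)$ is the tensor product over $p$ of the matrices $R_p=(\rho_{|i-j|})_{0\leqslant i,j\leqslant e}$, where

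$$\rho_j=p^{-j/2}\sum_{i\geqslant0}\lambda_f(p^{i+j})\lambda_f(p^i)p^{-i}\Big/\sum_{i\geqslant0}\lambda_f(p^i)^2p^{-i}.$$

The involution at $p\mid M$ replaces the exponent $j$ of $p$ in $d$ by $e-j$ and multiplies by $\eta_p=\eta_f(p^{v_p(L)})$. Therefore the class contributes

$$\gamma_k\langle f,f\rangle^{-1}\lambda_f(m)\lambda_f(n)\prod_p\xi_p,$$

where the inner product is taken at level $Mq$, and

$$\xi_p=(R_p^{-1})_{0,0}\ \text{ if }p\nmid D,\qquad \xi_p=\eta_p\,(R_p^{-1})_{0,e}\ \text{ if }p\mid D.$$

If $p\mid L$, then $\rho_j=(\lambda_f(p)/\sqrt p)^j$. By (2.2), $\xi_p$ depends on $f$ only through $\eta_p$, so it is a fixed linear combination of $1$ and $\eta_p$.

Now let $p\nmid Lq'$, $e\geqslant1$, and put $\lambda=\lambda_f(p)$. The Hecke recursion gives

$$\rho_1=\frac{\lambda\sqrt p}{p+1},\qquad \rho_{j+1}=\lambda p^{-1/2}\rho_j-p^{-1}\rho_{|j-1|}\quad(j\geqslant0).$$

For $e=1$ the first row of $R_p^{-1}$ is $(1,-\rho_1)/(1-\rho_1^2)$. For $e\geqslant2$ the recursion shows that it is

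$$(1,-\lambda p^{-1/2},p^{-1},0,\dots,0)\big/\big((1-p^{-2})(1-\rho_1^2)\big).$$

For $p\mid q/q'$ we obtain the factor in (2.5). For $p\mid M$ we obtain $(a+b\lambda)/(1-\rho_1^2)$ with $a,b$ independent of $f$, and

$$(1-\rho_1^2)^{-1}=(1+p^{-1})\sum_{j\geqslant0}\lambda_f(p^{2j})p^{-j}.$$

Thus $\xi_p$ is a series in $\lambda_f(p^j)$ with coefficients $O(p^{-j/2})$. Finally, the inner products at the levels $Mq$ and $Lq$ differ by the index $[\Gamma_0(L):\Gamma_0(M)]$. This proves (2.8). If $L=M$, then $e=0$ for all $p\mid M$, so $\xi_f=\eta_f(D)$. $\square$

For $D=m=n=1$ all terms of (2.7) are positive. Hence $\sum_{f\in\mathcal F(M)}\omega_f\ll1$.

## 3. Central values and central derivatives

Let $f\in\mathcal F(N)$ and $Q=q\sqrt N$. The form $f\otimes\chi$ is primitive of level $Nq^2$. The function $\Lambda(s)=(Q/2\pi)^s\Gamma(s+\frac{k-1}2)L(s,f\otimes\chi)$ is entire and satisfies

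$$\Lambda(s)=w_f\Lambda(1-s),\qquad w_f=i^k\chi(-N)\eta_f(N).\tag{3.1}$$

The sign does not depend on $q'$, because the local root number at $p\mid q$ is $(\frac{-1}p)$ whether or not $p$ divides $q'$.

Suppose $w_f=(-1)^\nu$ with $\nu\in\{0,1\}$. We integrate $\Lambda(\frac12+s)s^{-1-\nu}$ over $\operatorname{Re}s=1$, shift the line to $\operatorname{Re}s=-1$ and use (3.1). This gives

$$L^{(\nu)}(\tfrac12,f\otimes\chi)=2\sum_{n\geqslant1}\frac{\lambda_f(n)\chi(n)}{\sqrt n}\,V\Big(\frac nQ\Big),\qquad V(y)=\frac1{2\pi i}\int_{(1)}\frac{\Gamma(s+\frac k2)}{\Gamma(\frac k2)}\frac{(2\pi y)^{-s}}{s^{1+\nu}}\,ds.\tag{3.2}$$

For all $j,A\geqslant0$ we have

$$y^jV^{(j)}(y)\ll y^{-\varepsilon}(1+y)^{-A}.\tag{3.3}$$

If $w_f=1$, then $\Lambda'(\frac12)=0$, whence

$$|L'(\tfrac12,f\otimes\chi)|\ll|L(\tfrac12,f\otimes\chi)|\log q.\tag{3.4}$$

We use two known results about a primitive form $g$ with trivial character. The first is $L(\frac12,g)\geqslant0$ (Waldspurger, Guo [Gu]). The second is a nonvanishing theorem (Waldspurger; see [FH, Theorem B]). Prescribe the components of a quadratic character $\psi$ at finitely many places, in such a way that $g\otimes\psi$ has sign $+1$. Then $L(\frac12,g\otimes\psi)\ne0$ for infinitely many such $\psi$. The following consequence goes back to Gross and Zagier.

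**Lemma 3.1.** *If $g$ has weight two and sign $-1$, then $L'(\frac12,g)\geqslant0$.*

*Proof.* Let $\psi$ be the character of an imaginary quadratic field in which $2$ and all primes dividing the level of $g$ split. Then $g\otimes\psi$ has sign $+1$, so the field can be chosen with $L(\frac12,g\otimes\psi)>0$. By [GZ, Theorem I.6.3], the product $L'(\frac12,g)L(\frac12,g\otimes\psi)$ is a positive multiple of the Néron–Tate height of the $g$-component of a Heegner divisor. This height is nonnegative. $\square$

## 4. A partition of the cubic moment

We cube (3.2), extract from each variable its part composed of primes dividing $N$, and apply (2.1) to two of the factors. For $w_f=(-1)^\nu$ this gives

$$\begin{aligned}L^{(\nu)}(\tfrac12,f\otimes\chi)^3={}&8\sum_{\ell_1,\ell_2,\ell_3\mid N^\infty}\ \prod_{i=1}^3\frac{\lambda_f(\ell_i)\chi(\ell_i)}{\sqrt{\ell_i}}\sum_{(d,Nq)=1}\frac1d\\&\times\sum_{(n_1n_2n_3,N)=1}\frac{\chi(n_1n_2n_3)\lambda_f(n_1)\lambda_f(n_2n_3)}{\sqrt{n_1n_2n_3}}\,V\Big(\frac{\ell_1n_1}Q\Big)V\Big(\frac{d\ell_2n_2}Q\Big)V\Big(\frac{d\ell_3n_3}Q\Big).\end{aligned}\tag{4.1}$$

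We divide the range of $(n_1,n_2,n_3)$ into dyadic boxes by a smooth partition of unity. By (3.3), up to a negligible error we may keep only $d\leqslant q^{1+\varepsilon}$ and the boxes whose sides $X_i$ satisfy

$$\tfrac12\leqslant X_1,X_2,X_3\leqslant q^{1+\varepsilon}.\tag{4.2}$$

Put $X=X_1X_2X_3$. The inner sum in (4.1) becomes $q^{3\varepsilon}$ times a sum of $O(\log^3q)$ expressions

$$P_f=X^{-1/2}\sum_{(n_1n_2n_3,N)=1}\chi(n_1n_2n_3)\lambda_f(n_1)\lambda_f(n_2n_3)\,W\Big(\frac{n_1}{X_1},\frac{n_2}{X_2},\frac{n_3}{X_3}\Big).\tag{4.3}$$

Here $W$ is independent of $f$ and supported in $[1,2]^3$, and each of its derivatives is bounded uniformly in all parameters.

The expression (4.3) makes sense for $f\in\mathcal F(M)$ with any $M\mid N$. For

$$M\mid N,\qquad D\|M,\qquad\ell\mid N^\infty,\qquad(\ell,M)=1\tag{4.4}$$

we introduce the twisted sum over primitive forms

$$\mathcal T(M,D,\ell)=\sum_{f\in\mathcal F(M)}\omega_f\,\eta_f(D)\lambda_f(\ell)P_f\tag{4.5}$$

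and its counterpart over the whole space

$$\mathcal S(M,D,\ell)=X^{-1/2}\sum_{(n_1n_2n_3,N)=1}\chi(n_1n_2n_3)\,W\Big(\frac{n_1}{X_1},\frac{n_2}{X_2},\frac{n_3}{X_3}\Big)\Delta_{M,D}(n_1,\ell n_2n_3).\tag{4.6}$$

**Proposition 4.1.** *Assume (4.2), (4.4) and $\ell\leqslant q^5$. Then*

$$\mathcal S(M,D,\ell)\preccurlyeq\ell^{1/2}.\tag{4.7}$$

The proof is postponed to Sections 7–11.

## 5. Estimation of the cubic moment

Put $\theta=\frac12-\varepsilon$. For $\ell\leqslant q^5$, Proposition 4.1 gives

$$\mathcal S(M,D,\ell)\preccurlyeq\ell^\theta.\tag{5.1}$$

For $\ell>q^5$, (2.4) gives $\mathcal S\ll q^2\tau(\ell)\ll\ell^\theta$. Hence (5.1) holds for all $\ell$. We claim that also

$$\mathcal T(M,D,\ell)\preccurlyeq\ell^\theta.\tag{5.2}$$

Indeed, Lemma 2.1 yields

$$\mathcal T(M,D,\ell)=\mathcal S(M,D,\ell)-\sum_{\substack{L\mid M\\L<M}}\ \sum_{D'\|L}\ \sum_{\substack{\ell'\mid M^\infty\\(\ell',L)=1}}\gamma(D',\ell')\,\mathcal T(L,D',\ell\ell').$$

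The series $\sum_{\ell'\mid M^\infty}\ell'^{\theta-1/2}$ converges, so (5.2) follows by induction on $M$.

*Proof of Theorem 1.4.* We detect the condition $w_f=(-1)^\nu$ by the factor $\frac12(1+(-1)^\nu i^k\chi(-N)\eta_f(N))$, and insert (4.1). By (2.2), the product $\lambda_f(\ell_1)\lambda_f(\ell_2)\lambda_f(\ell_3)$ equals $\eta_f(D)$ times a number of modulus at most $1$. Both this number and $D\|N$ are independent of $f\in\mathcal F(N)$. Therefore (5.2) with $M=N$ and $\ell=1$ bounds the sum (1.5) by

$$\preccurlyeq\sum_{\ell_1,\ell_2,\ell_3\mid N^\infty}(\ell_1\ell_2\ell_3)^{-1/2}\sum_{d\leqslant q^{1+\varepsilon}}d^{-1}\preccurlyeq1.\qquad\square$$

*Proof of Theorem 1.1.* For $k=2$, all terms in (1.5) are nonnegative by the results of Section 3, for both values of $\nu$. We may therefore remove the weights by (2.6). The case $\nu=1$ accounts for the forms with $w_f=-1$. The case $\nu=0$ together with (3.4) accounts for the others. $\square$

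*Proof of Corollary 1.2.* Here $f\otimes\chi$ denotes the primitive form attached to the twist. Let $N_f$ be the level of $f$. Write $\chi=\chi_0\chi_1$, where the conductor of $\chi_0$ is composed of primes dividing $2N_f$ and that of $\chi_1$ is prime to $2N_f$. There are finitely many possibilities for $\chi_0$, so we may assume $\chi_1\neq1$. Apply Theorem 1.1 to $\chi_1$, taking for $N$ the level of $f\otimes\chi_0$. $\square$

## 6. Heights of rational points

We now derive Corollary 1.3. As above, after replacing $E$ by one of finitely many twists we may assume $|d|>1$ and $(d,2N)=1$, where $N$ is the conductor of $E$. Let $f$ be the primitive form attached to $E$, and let $\chi_d=(\frac d\cdot)$.

Distribute the discriminants $d$ into finitely many classes according to their sign and to the values $\chi_d(p)$ for $p\mid 2N$. The root number of $E_d$ is $\chi_d(-N)$ times that of $E$. For each class with root number $-1$, the nonvanishing theorem provides a fundamental discriminant $d'\ne1$, which we fix, such that

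$$dd'<0,\qquad\chi_{d'}(p)=\chi_d(p)\ \text{ for }p\mid2N,\qquad L(\tfrac12,f\otimes\chi_{d'})\ne0.$$

Put $K=\mathbb Q(\sqrt{dd'})$, $F=K(\sqrt d)$ and $c=(d,d')$. The discriminant of $K$ is $dd'/c^2$, and all primes dividing $N$ split in $K$. The quadratic character of $F/K$ is a ring class character of conductor $c$, and $(c,N)=1$. Let $\sigma$ generate $\operatorname{Gal}(F/K)$.

In this situation the Gross–Zagier formula, in the form of [CST, Theorem 1.1], gives a point $R\in E(F)$ with $\sigma R=-R$ and

$$\hat h(R)=c_E\,u^2\,|dd'|^{1/2}\,L'(\tfrac12,f\otimes\chi_d)\,L(\tfrac12,f\otimes\chi_{d'}).\tag{6.1}$$

Here $c_E>0$ depends only on $E$, and $u\leqslant3$ is half the number of units in the order of conductor $c$. Thus $R$ has infinite order, and $\hat h(R)\ll|d|^{5/6+\varepsilon}$ by (1.3).

Let $\tau$ be the nontrivial automorphism of $F$ fixing $\sqrt d$. Then $R+\tau R$ defines a point of $E_d(\mathbb Q)$, and $R-\tau R$ defines a point of $E_{d'}(\mathbb Q)$. By the theorem of Gross–Zagier and Kolyvagin [Ko], these two groups have ranks one and zero respectively. Hence $R+\tau R$ differs from $2R$ by a torsion point. It has infinite order and height $4\hat h(R)$, and the height of a generator is no larger. This proves (1.4).

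It remains to establish Proposition 4.1.

## 7. Completing the sum $\mathcal S$

We insert (2.3) into (4.6). The diagonal terms occur only if $X_2X_3\ll X_1$, so they contribute $O(X_2X_3X^{-1/2})=O(1)$. By Weil's bound and $J_{k-1}(x)\ll x$, the moduli $c>q^{20}$ also contribute $O(1)$. The remaining moduli are divided into segments $c\sim C$. Put

$$b=\ell/D\asymp\ell,\qquad C_0=\sqrt{bX},\qquad B=C+C_0.\tag{7.1}$$

We factor $c=c_0c_1c_2$, where $c_1$ is the part of $c$ prime to $N$, and $c_0$ is the product of the primes $p\mid N$ which divide $c$ exactly once. Thus $c_2\mid N^\infty$ is squarefull. Let $N_0$ be the product of the primes dividing $N$ but not $c_2$. There are $\preccurlyeq1$ choices for $(C,c_0,c_2)$, and we fix one of them. The variable that is left is $c_1=qr$ with $(r,N)=1$.

The function

$$a(\mathbf n)=\mathbf 1_{(n_1n_2n_3,N)=1}\,\chi(n_1n_2n_3)\,S(n_1,\bar D\ell n_2n_3;c)$$

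has period $\tilde c=N_0c_1c_2\asymp c$ in each variable. By Poisson's formula it suffices to prove $\mathcal S(C)\preccurlyeq b^{1/2}$, where

$$\mathcal S(C)=\sqrt X\sum_{c\sim C}\frac1c\sum_{\mathbf m\in\mathbb Z^3}G(\mathbf m;c)\,I(U,\mathbf y),\qquad U=\frac{C_0}c,\quad y_i=\frac{m_iX_i}{\tilde c},\tag{7.2}$$

$$G(\mathbf m;c)=\tilde c^{-3}\sum_{\mathbf n\,(\mathrm{mod}\,\tilde c)}a(\mathbf n)\,e(\mathbf m\cdot\mathbf n/\tilde c),\tag{7.3}$$

$$I(U,\mathbf y)=\int_{\mathbb R^3}W(\mathbf x)\,J_{k-1}\big(4\pi U\sqrt{x_1x_2x_3}\big)\,e(-\mathbf y\cdot\mathbf x)\,d\mathbf x.\tag{7.4}$$

The phases of both $G$ and $I$ are governed by the rational number

$$z=\frac{y_1y_2y_3}{U^2}=\frac{c^2m_1m_2m_3}{b\,\tilde c^3}=\frac{u\,m_1m_2m_3}{c_1},\qquad u=\frac{Dc_0^2}{\ell N_0^3c_2}.\tag{7.5}$$

## 8. Evaluation of $G(\mathbf m;c)$

The part of $G$ prime to $N$ was computed by Conrey and Iwaniec. We quote their result, which consists of Lemma 10.2 and formulas (11.7), (11.9), (11.12) of [CI]. The bound in (8.2) depends on Deligne's work. Let $R(m;g)$ denote the Ramanujan sum.

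**Lemma 8.1** (Conrey–Iwaniec). *Let $c_1=qr$, $h=(r,q)$ and $g=(m_1m_2m_3,q)$. The sum*

$$c_1^{-3}\sum_{\mathbf n\,(\mathrm{mod}\,c_1)}\chi(n_1n_2n_3)\,S(n_1,n_2n_3;c_1)\,e(\mathbf m\cdot\mathbf n/c_1)$$

*vanishes unless $(m_1,r)=(g,h)=1$. In that case put $q_1=q/gh$. The sum then equals*

$$\Big(\frac{-1}{gq_1}\Big)\,e\Big(\frac{m_1m_2m_3}{c_1}\Big)\frac h{c_1q\,\varphi(g)}\prod_{i=1}^3R(m_i;g)\cdot H(\overline{rgh}\,m_1m_2m_3;q_1).\tag{8.1}$$

*Here $H(w;1)=1$, and for $(w,q_1)=1$*

$$H(w;q_1)=\sum_{\psi\,(\mathrm{mod}\,q_1)}H_\psi\,\psi(w),\qquad H_\psi\ll q_1^{1/2+\varepsilon}.\tag{8.2}$$

Let $e_p$ be the additive character of $\mathbb Q_p$ with kernel $\mathbb Z_p$, normalized so that $e(x)=\prod_pe_p(x)$ for $x\in\mathbb Q$.

**Lemma 8.2.** *Keep the notation $g,h,q_1$. We have $G(\mathbf m;c)=0$ unless*

$$(m_1,r)=(g,h)=(\ell m_1m_2m_3,c_2)=1.$$

*Under these conditions*

$$G(\mathbf m;c)=G_0\;e(z)\prod_{p\mid N_0}e_p(-z)\cdot\frac h{cq\,\varphi(g)}\prod_{i=1}^3R(m_i;g)\cdot H(u\,\overline{rgh}\,m_1m_2m_3;q_1).\tag{8.3}$$

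*The factor $G_0$ is bounded. It depends on $\mathbf m$ and $r$ only through $h$ and their residues modulo $N$.*

*Proof.* By the Chinese remainder theorem, $G$ is a product of three sums, to the moduli $N_0$, $c_1$ and $c_2$. The first is bounded and depends only on residues modulo $N$.

In the second, let $\alpha$ and $\beta$ be the inverses modulo $c_1$ of $c/c_1$ and $\tilde c/c_1$. The Kloosterman sum is $S(n_1,\alpha^2bn_2n_3;c_1)$ and the exponential is $e(\beta\,\mathbf m\cdot\mathbf n/c_1)$. After rescaling $n_3$, we get $\chi(\ell D)$ times the sum of Lemma 8.1 at the point $(\beta m_1,\beta m_2,\beta m_3/\alpha^2b)$. The product of these coordinates is $um_1m_2m_3$ modulo $c_1$. By (7.5), the exponential in (8.1) is then $\prod_{p\mid c_1}e_p(z)$.

For the third, let $p^j\|c_2$, so that $j\geqslant2$ and $p\nmid D$. Put $\mathbf v=\mathbf m/\tilde c$. The factor at $p$ is

$$p^j\int_{(\mathbb Z_p^\times)^3}\int_{\mathbb Z_p^\times}e_p\Big(\frac{x_1t+bx_2x_3/t}c+\mathbf v\cdot\mathbf x\Big)\,dt\,d\mathbf x.$$

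A Kloosterman sum modulo $p^j$ vanishes if exactly one of its arguments is divisible by $p$. Hence the factor is zero if $p\mid\ell$, and otherwise we may let $x_1$ run over all of $\mathbb Z_p$. The integral over $x_1$ forces $t\equiv-cv_1\pmod{p^j}$, so $p\nmid m_1$. Put $\kappa=b/(c^2v_1)$, which has valuation $-j$. We are left with

$$e_p(z)\int_{(\mathbb Z_p^\times)^2}e_p\big(-\kappa(x_2-v_3/\kappa)(x_3-v_2/\kappa)\big)\,dx_2\,dx_3.$$

Since $j\geqslant2$, the integral of $e_p(-\kappa xx')$ over a pair of residue classes modulo $p$ is $p^{-j}$ if both classes are zero, and it vanishes otherwise. The factor at $p$ is therefore $p^{-j}e_p(z)$ if $p\nmid m_2m_3$, and zero otherwise.

Finally, the denominator of $z$ is composed of primes dividing $Nc_1$. Hence $\prod_{p\mid c_1c_2}e_p(z)=e(z)\prod_{p\mid N_0}e_p(-z)$. Absorbing $c_0$ and the signs in $G_0$, we obtain (8.3). $\square$

## 9. Estimation of $I(U,\mathbf y)$

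As in [CI], the factor $e(z)$ in (8.3) removes the oscillation of the integral when $U$ is large. Let $\mathcal D_j$ denote any product of $j$ of the operators $U\partial/\partial U$ and $y_i\partial/\partial y_i$.

**Lemma 9.1.** (i) *If $U\leqslant q^\varepsilon$, then for all $j,A\geqslant0$*

$$\mathcal D_jI\ll Uq^{j\varepsilon}\prod_{i=1}^3(1+q^{-\varepsilon}|y_i|)^{-A}.\tag{9.1}$$

(ii) *If $U\geqslant1$, then $I\ll(U+|\mathbf y|)^{-A}$ unless $|y_i|\asymp U$ for all $i$. In any region of the latter kind*

$$\mathcal D_j\big(e(z)I\big)\ll U^{-2}.\tag{9.2}$$

*Proof.* Part (i) follows by partial integration from $x^jJ_{k-1}^{(j)}(x)\ll x(1+x)^j$.

For (ii) write $J_{k-1}(4\pi x)=x^{-1/2}\sum_\pm J_\pm(x)e(\pm2x)$, where $x^jJ_\pm^{(j)}(x)\ll1$ for $x\geqslant1$. The phase in (7.4) is then $\pm2U\sqrt{x_1x_2x_3}-\mathbf y\cdot\mathbf x$. Unless all $\pm y_i$ are positive and of order $U$, one of its partial derivatives has size $\gg U+|\mathbf y|$ on the support of $W$. Partial integration then saves any power of $U+|\mathbf y|$, also after applying $\mathcal D_j$.

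In the remaining case $|z|\asymp U$, and we substitute $x_i=zt_i/y_i$. The contribution to $e(z)I$ becomes

$$U^{-1/2}\int F(\mathbf t;U,\mathbf y)\,e(z\Phi(\mathbf t))\,d\mathbf t,\qquad\Phi(\mathbf t)=1+2\sqrt{t_1t_2t_3}-t_1-t_2-t_3.$$

As a function of $\mathbf t$, the amplitude $F$ is supported in a fixed compact subset of $(0,\infty)^3$. It has bounded derivatives in $\mathbf t$, $\log U$ and $\log|y_i|$.

The only critical point of $\Phi$ is $(1,1,1)$. There $\Phi=0$, and the Hessian has the eigenvalues $\frac12,-1,-1$. By stationary phase [Hö, Theorem 7.7.5] the integral is $O(|z|^{-3/2})$. Applying $\mathcal D_j$ introduces factors $(z\Phi)^n$ with $n\leqslant j$. These do not change the bound, because $\Phi^n$ vanishes to order $2n$ at the critical point. $\square$

We speak of case (i) if $C_0\leqslant q^\varepsilon C$, and of case (ii) otherwise. In both cases the sum (7.2) can be restricted, with a negligible error, to

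$$|m_i|\preccurlyeq B/X_i.\tag{9.3}$$

In case (ii) we can assume in addition that $|y_i|\asymp U$ for all $i$. In particular, the terms with $m_1m_2m_3=0$ matter only in case (i).

Next fix the signs of the $m_i$ and a box $|m_i|\sim M_i$ with $M_i\geqslant1$. In this box

$$|z|\asymp Z=M_1M_2M_3/bC.$$

Put $T=q^\varepsilon(1+Z)$ in case (i) and $T=q^\varepsilon$ in case (ii). In case (i) we have $B\preccurlyeq C$, and (9.3) gives $Z\preccurlyeq B^2/C_0^2$. In case (ii) we have $Z\asymp C_0/C$. Hence in both cases

$$ZC/B\ll T\preccurlyeq B^2/C_0^2.\tag{9.4}$$

**Lemma 9.2.** *In the above box, for $c\sim C$ and up to a negligible error,*

$$e(z)I=\frac{C_0C^2}{B^3\sqrt T}\int_{\mathbb R^4}\Omega(\mathbf s)\,c^{is_0}|m_1|^{is_1}|m_2|^{is_2}|m_3|^{is_3}\,d\mathbf s\int_{-T}^T\Omega_0(t)|z|^{it}\,dt,\tag{9.5}$$

*where $\|\Omega\|_1\preccurlyeq1$ and $\|\Omega_0\|_\infty\preccurlyeq1$.*

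*Proof.* In case (i) multiply $I$ by a smooth cutoff which equals $1$ on the box, and apply Mellin inversion in $c$ and the $|m_i|$. By (9.1) the transform has $L^1$-norm $\preccurlyeq C_0/C\preccurlyeq C_0C^2/B^3$. Treat $e(z)$ in the same way, as a function of $|z|\asymp Z$. Its Mellin transform is $O((1+Z)^{-1/2})$ by the second derivative test. The range $|t|>T$ is negligible by partial integration.

In case (ii) apply the first step to $e(z)I$, using (9.2) and $U^{-2}\asymp C_0C^2/B^3$. Apply the second step to the constant function $1$. $\square$

## 10. Bilinear forms

We need a form of the large sieve which allows two of the variables to be tied together.

**Lemma 10.1.** *Let $T\geqslant1$, and let $|\alpha(m,r)|\leqslant1$ and $|\beta(n,n')|\leqslant1$. Suppose $\alpha$ and $\beta$ are supported on positive integers in dyadic boxes, on which $mr\asymp A_1$ and $nn'\asymp A_2$ respectively. Then for any modulus $P$*

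$$\begin{aligned}&\sum_{\psi\,(\mathrm{mod}\,P)}\int_{-T}^T\Big|\sum_{m,r}\alpha(m,r)\psi(m)\bar\psi(r)\Big(\frac mr\Big)^{it}\Big|\,\Big|\sum_{n,n'}\beta(n,n')\psi(nn')(nn')^{it}\Big|\,dt\\&\qquad\ll(PT+A_1)^{1/2}(PT+A_2)^{1/2}(A_1A_2)^{1/2+\varepsilon}.\end{aligned}\tag{10.1}$$

*Proof.* By Cauchy's inequality it suffices to bound the two mean squares. Majorize the interval $[-T,T]$ by a Fejér kernel and use the orthogonality of characters. The first mean square is $O(PT)$ times the number of solutions of

$$mr'\equiv m'r\pmod P,\qquad mr'-m'r\ll A_1/T.$$

By the divisor bound this number is $O(A_1^{1+\varepsilon}(1+A_1/PT))$. The second mean square is treated in the same way. $\square$

## 11. Estimation of $\mathcal S(C)$

We begin with the terms $m_1m_2m_3=0$, so that we are in case (i). Here $g=q$ and $h=q_1=1$. By (8.3) and (9.1),

$$G\preccurlyeq\frac1{Cq^2}\prod_{i=1}^3(m_i,q),\qquad I\ll\frac{C_0}C.$$

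There are $O(C/q)$ moduli, and $\sum_{|m|\leqslant x}(m,q)\preccurlyeq q+x$. By (9.3), the terms with $m_3=0$ contribute

$$\preccurlyeq\frac{C_0\sqrt X}{C^2q^2}\Big(q+\frac C{X_1}\Big)\Big(q+\frac C{X_2}\Big)=\sqrt b\,\prod_{i=1}^2\Big(\frac{\sqrt X}C+\frac{\sqrt X}{qX_i}\Big).\tag{11.1}$$

We have $\sqrt X\ll C_0\preccurlyeq C$, and $\sqrt X\preccurlyeq qX_i$ by (4.2). Hence (11.1) is $\preccurlyeq\sqrt b$. The same argument applies to $m_1=0$ and to $m_2=0$.

For the other terms we fix the signs and the box $|m_i|\sim M_i$, and write

$$|m_i|=\mu_ig_im_i',\qquad r=hr',$$

where $\mu_i\mid N^\infty$, $(m_i',N)=1$ and $g_i=(m_i,q)$. Thus $g$ is the least common multiple of the $g_i$, and $R(m_i;g)$ is a constant of modulus at most $g_i$. We fix $\mu_i$, $g_i$, $h$ and the residues of $m_i'$ and $r'$ modulo $N$. This can be done in $\preccurlyeq1$ ways, and it makes $G_0$ constant. Each remaining condition of summation involves only one variable, except for $(m_1,r)=1$.

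Let $\ell_0$ be the part of the denominator of $z$ composed of primes dividing $N_0$, and put $\mu=\mu_1\mu_2\mu_3$. We may assume $(\ell,c_2)=1$, so that $\ell\mid N_0^\infty$. Then (7.5) shows that $\ell_0$ is fixed and

$$\ell/\mu\ll\ell_0\ll\ell.\tag{11.2}$$

Put $w=m_1'm_2'm_3'\,\overline{r'}$, which is a unit modulo $q_1\ell_0$. For some fixed $a$ prime to $\ell_0$ we have

$$\prod_{p\mid N_0}e_p(-z)=e\Big(\frac{aw}{\ell_0}\Big)=\frac1{\varphi(\ell_0)}\sum_{\psi\,(\mathrm{mod}\,\ell_0)}\tau(\bar\psi)\psi(aw),$$

where the Gauss sums satisfy $|\tau(\bar\psi)|\leqslant\ell_0^{1/2}$. By (8.2), the product of this factor and the factor $H$ in (8.3) is a linear combination of the $\psi(w)$, with $\psi$ modulo $q_1\ell_0$. Its coefficients are $\preccurlyeq(q_1/\ell_0)^{1/2}$.

We now insert (8.3) and (9.5) into (7.2), and apply Lemma 10.1 with $P=q_1\ell_0$ to the pairs $(m_1',r')$ and $(m_2',m_3')$. The contribution under consideration is

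$$\preccurlyeq\frac{\sqrt X}C\cdot\frac{C_0C^2}{B^3\sqrt T}\cdot\frac{hg_1g_2g_3}{Cqg}\Big(\frac{q_1}{\ell_0}\Big)^{1/2}(PT+A_1)^{1/2}(PT+A_2)^{1/2}(A_1A_2)^{1/2},\tag{11.3}$$

where

$$A_1=\frac{M_1C}{\mu_1g_1qhc_2},\qquad A_2=\frac{M_2M_3}{\mu_2\mu_3g_2g_3}.$$

The three quantities $PT$, $A_1$ and $A_2$ have a common bound. Indeed, by (9.3), (9.4), (11.2) and (4.2),

$$PT\preccurlyeq\frac{q\ell B^2}{C_0^2}\ll\frac{qB^2}X,\qquad A_1\preccurlyeq\frac{B^2}{qX_1}\preccurlyeq\frac{qB^2}X,\qquad A_2\preccurlyeq\frac{B^2}{X_2X_3}\preccurlyeq\frac{qB^2}X.$$

Moreover $M_1M_2M_3=bCZ$, so (9.4) and (11.2) give

$$A_1A_2\ll\frac{\ell ZC^2}{\mu g_1g_2g_3qh}\ll\frac{\ell_0TBC}{g_1g_2g_3qh}.$$

We substitute these bounds into (11.3) and recall that $q_1=q/gh$. The result is

$$\preccurlyeq\frac{C_0}{\sqrt X}\Big(\frac CB\Big)^{1/2}\Big(\frac{g_1g_2g_3}{g^3}\Big)^{1/2}\leqslant\sqrt b.\tag{11.4}$$

Together, (11.1) and (11.4) give $\mathcal S(C)\preccurlyeq\sqrt b$. This proves Proposition 4.1, and with it all the results stated in Section 1.
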